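\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{lmodern,microtype}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{float}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}[section]
\floatname{algorithm}{Algorithm}

\newcommand{\R}{\mathbb R}
\newcommand{\ball}{\mathbb B}
\newcommand{\gph}{\operatorname{gph}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert#1\rVert}
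\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\bx}{\bar x}
\newcommand{\tM}{\widetilde M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title{On the Deterministic Complexity of\\ Strongly Regular Nonsmooth Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that regularity and semismoothness$^*$ do not suffice for an
efficient deterministic Newton-type method. Let $f:\R^n\to\R^n$ be a
piecewise affine bijection such that $f$ and $f^{-1}$ are Lipschitz with
constant $\kappa$. Consider any deterministic method that uses values and
generalized derivatives of $f$. We construct such an equation on which the
method makes $\exp(c\min\{n^{1/14},\kappa^{1/6}\})$ evaluations without once
reducing the initial residual. Here $c>0$ is an absolute constant. The
solution lies at distance one from the initial point, and the Jacobian is
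the identity at every iterate. These maps preserve volume, and a random walk
solves all such equations with polynomially many evaluations. Randomization
therefore gives a superpolynomial gain.

The proof rests on a deterministic online form of Johnson--Lindenstrauss
dimension reduction. We embed $N$ adaptively chosen Euclidean points, one at
a time and irrevocably, in dimension $O(\log^{14}N)$ with distortion
$O(\log^6N)$. The bounds do not depend on the ratio of the largest distance
to the smallest.
\end{abstract}

\noindent\textbf{Keywords:} semismooth$^*$ Newton method; semilocal
convergence; strong metric regularity; oracle complexity; online embeddings.

\medskip
\noindent\textbf{Mathematics Subject Classification:} 49J53; 49M15; 65H10;
65Y20; 68Q17; 46B85.

\section{Introduction}
The semismooth$^*$ Newton method of Gfrerer and Outrata~\cite{GO2021}
converges superlinearly near a solution at which the mapping is
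semismooth$^*$ and strongly metrically regular. Semilocal theorems aim to
replace the unknown neighborhood by a condition on a given initial point.
Kantorovich-type results for nonsmooth problems are due to Qi and
Sun~\cite{QS1993} and Cibulka et al.~\cite{CDPRV}. Roubal~\cite{R2026} proved
one for the semismooth$^*$ method. Each of these theorems needs, in addition
to regularity, a quantitative bound on the error of the linear model.
Regularity and semismoothness$^*$ give such a bound by
compactness~\cite[Proposition~3.4]{R2026}, but the argument does not control
its size.

We ask whether a better method could do without this additional bound.
Consider the equation
\[
 f(x)=0,
\]
where $f:\R^n\to\R^n$ is piecewise affine and
\begin{equation}\label{eq:bilip}
 \kappa^{-1}\norm{x-x'}\le\norm{f(x)-f(x')}\le\kappa\norm{x-x'}
 \quad\text{for all}\quad x,x'\in\R^n.
\end{equation}
The assumptions of the local theory then hold at every point, with known
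constants. There is exactly one solution, and it lies within
$\kappa\norm{f(x_1)}$ of the initial point $x_1$. A search over a net halves
the residual with $(1+4\kappa^2)^n$ evaluations. Can a Newton method, with a
suitable globalization, halve it with a number of evaluations polynomial in
$n$ and $\kappa$?

The answer is negative for every deterministic method.
Theorem~\ref{thm:lower} gives, for each such method, a map with
\eqref{eq:bilip} whose evaluation points satisfy
\[
 \norm{f(x_t)}\ge\norm{f(x_1)}=1
 \quad\text{for all}\quad
 t\le\exp\bigl(c\min\{n^{1/14},\kappa^{1/6}\}\bigr).
\]
The method may use all local information at these points. The maps in the
theorem preserve volume. Theorem~\ref{thm:walk} shows that a random walk
halves the residual of every volume-preserving map with \eqref{eq:bilip} in
$O(n^5\kappa^4\log(2n\kappa))$ steps. Regular equations thus show a gap
between deterministic and randomized methods like the one known for the
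volume of a convex body~\cite{BF1987,DFK1991}.

We use a resisting oracle in the sense of Nemirovski and
Yudin~\cite{NY1983}. Its answers lie in an affine subspace that misses the
origin. They must also satisfy \eqref{eq:bilip}. The oracle therefore has to
embed the evaluation points in a space of lower dimension, although each
point is chosen after the earlier images are known.
Theorem~\ref{thm:embed} gives such an embedding and is the main step of the
proof. Three shears then interpolate the answers by a bijection of $\R^n$.

If $\nabla f$ is Lipschitz with constant $H$, a damped Newton method halves
the residual in $O(1+\kappa^2H\norm{f(x_1)})$ steps~\cite{PT2020}. For
nonsmooth problems, global convergence is known for path
searches~\cite{Ralph1994} and, under monotonicity, for hybrids with splitting
methods~\cite{GOV}. These results give no bound in terms of $n$ and $\kappa$
for the class \eqref{eq:bilip}. Yudin and Gasnikov~\cite{YG2026} proved lower
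bounds for Gauss--Newton-type methods. Their examples have at least as many
unknowns as steps. Exponential lower bounds are known for Brouwer fixed
points~\cite{HPV1989}. Ding and Yuan~\cite{DY2026} proved one for the
deterministic computation of Goldstein stationary points, a problem in which
randomization also helps~\cite{JKLSZ}. Neither of these two problems assumes
regularity. We know of no earlier superpolynomial lower bound under
\eqref{eq:bilip}.

The Johnson--Lindenstrauss lemma~\cite{JL1984} reduces the dimension of a
point set that is fixed in advance. A fixed linear map fails against adaptive
points, since an opponent can learn a vector in its kernel. Terminal
embeddings~\cite{NN2019} allow arbitrary new points, but preserve only their
distances to a fixed set. Indyk et al.~\cite{IMSZ} gave randomized online
embeddings for nonadaptive sequences. Their bounds depend on the ratio of the
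largest distance to the smallest. Newman and Rabinovich~\cite{NR} studied
deterministic online embeddings and asked how small the dimension can be.
Bhore, Filtser, and T\'oth~\cite{BFT} gave such an embedding of general
metrics into Hilbert space. We need both a small dimension and a bound free
of the distance ratio, because a method may use arbitrarily short steps.

Vector norms are Euclidean. For matrices, $\norm\cdot$, $\norm\cdot_F$, and
$\norm\cdot_*$ are the operator, Frobenius, and nuclear norms, and $\preceq$
is the semidefinite order. The symbol $\nabla$ denotes the Jacobian of a
mapping or the gradient of a function. Closed and open balls are
$\ball[x,\rho]$ and $\ball(x,\rho)$. The letters $c$ and $C$ and the symbol
$O(\cdot)$ refer to positive absolute constants.

Section~\ref{sec:prelim} fixes the problem class and the oracle.
Section~\ref{sec:embed} constructs the online embedding.
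Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:upper}
gives the two upper bounds.

\section{Preliminaries and the Oracle Model}\label{sec:prelim}
A continuous map is \emph{piecewise affine} if its domain is a finite union
of full-dimensional convex polyhedra on each of which the map is affine.

\begin{definition}
For $\kappa\ge1$, let $\cF(n,\kappa)$ be the set of maps $f:\R^n\to\R^n$ that
satisfy \eqref{eq:bilip}. Let $\cF_0(n,\kappa)$ consist of the piecewise
affine maps in $\cF(n,\kappa)$ whose Jacobian has determinant one on every
piece.
\end{definition}

The range of $f\in\cF(n,\kappa)$ is closed, and it is open by invariance of
domain. Hence $f$ is a bijection whose inverse is Lipschitz with constant
$\kappa$. In particular, $f$ has a unique zero $\bx$ and is strongly
metrically regular around each point of its graph. A map in $\cF_0(n,\kappa)$
also preserves Lebesgue measure. Its graph is a finite union of convex sets,
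so it is semismooth$^*$ everywhere~\cite[Propositions~3.4 and~3.5]{GO2021}.

Two maps have the same \emph{germ} at $x$ if they agree on some neighborhood
of $x$.

\begin{definition}\label{def:method}
A \emph{deterministic method} consists of an initial point $x_1$ and, for
each $t\ge1$, a rule that assigns a point $x_{t+1}$ to the germs of $f$ at
$x_1,\dots,x_t$. The rules may depend on $n$ and $\kappa$. A method that stops
repeats its output.
\end{definition}

The germ determines the value, the derivatives of all orders, the Clarke
Jacobian, the graphical derivative, and the limiting coderivative. It does
not reveal the size of a neighborhood on which a local formula is valid.
Definition~\ref{def:method} covers semismooth, semismooth$^*$, and
quasi-Newton methods with line searches, trust regions, continuation, or
restarts. Every point at which $f$ is examined counts as one evaluation. This
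includes trial points and points used in an approximation step. All other
computation is free.

\begin{lemma}\label{lem:extend}
Let $P\subset\R^p$ be finite and let $\psi:P\to\R^q$ be Lipschitz with
constant $\Lambda>0$. Then $\psi$ has a piecewise affine extension to $\R^p$
that is Lipschitz with constant $3\Lambda$ and constant near each point of
$P$. It also has a $C^\infty$ extension with these two properties.
\end{lemma}
\begin{proof}
Extend $\psi$ by constants to the balls of radius $\varepsilon$ around the
points of $P$, and by zero outside $\ball(0,R)$. For small $\varepsilon$ and
large $R$, the result is Lipschitz with constant $2\Lambda$. Kirszbraun's
theorem~\cite{K1934} extends it to $\R^p$ with the same constant. Convolution
with a smooth probability density supported in $\ball[0,\varepsilon/2]$ gives
a compactly supported $C^\infty$ extension. Interpolate this extension
linearly on the standard triangulation of a cubic grid. The Jacobians converge
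uniformly as the mesh size tends to zero. A sufficiently fine grid gives the
piecewise affine extension.
\end{proof}

\section{Online Dimension Reduction}\label{sec:embed}
Points $x_1,\dots,x_N\in\R^n$ arrive one at a time. A choice made at time $t$
is \emph{online} if it depends only on the data received up to that time.

We build the embedding as a sum of smooth layers, one for each scale. A layer
separates the pairs of points whose distance is near its scale. It also
changes the Jacobian $A$ seen at all finer scales. Two things could then go
wrong. The norm of $A$ could grow from scale to scale, and the range of $A$
could fill the target space. To prevent the first, each layer is damped by
$I-A^\top A$ and $I-AA^\top$. To prevent the second, each layer shrinks $A$ in
all directions, at the cost of an error with bounded nuclear norm.

Let $N:=2^\ell$, where the integer $\ell$ exceeds a large absolute constant.
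Set
\begin{equation}\label{eq:param}
\begin{gathered}
 Q:=21\ell,\quad k:=10Q^2\ell,\quad L:=600\,Q\ell,\\
 \delta:=\frac1{100L},\quad \mu:=\frac{\delta}{60k},\quad
 m:=\frac{16L\ell}{\mu^2}.
\end{gathered}
\end{equation}
Thus $k=O(\ell^3)$, $1/\delta=O(\ell^2)$, $1/\mu=O(\ell^5)$, and
$m=O(\ell^{13})$. We use without comment that each fixed polynomial in $\ell$
below is at most $N/2$. For $A\in\R^{m\times n}$, put
\[
 M:=I_n-A^\top A\quad\text{and}\quad\tM:=I_m-AA^\top.
\]
Indices on $A$ carry over to $M$ and $\tM$. Note that $\tM A=AM$.

The first lemma controls the Jacobian at one point through any number of
scales. Its harmonic estimate is a matrix version of an argument familiar from
the cup game of Dietz and Sleator~\cite{DS1987}.

\begin{lemma}\label{lem:recursion}
Let $A_0:=0$ and
\[
 A_{w+1}:=A_w+\delta\tM_w(T_w-A_w)M_w\quad\text{for}\quad 0\le w<W.
\]
Suppose that the numbers $\tau_w:=\norm{T_w}_*$ satisfy $\tau_w\le L$ and
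$\sum_w\tau_w\le2NL$. Then
\[
 \norm{A_W}^2\le1-1/N\quad\text{and}\quad\norm{A_W}_F^2\le8L\ell.
\]
\end{lemma}
\begin{proof}
Consider one step from $A$ to $A_+$, and assume $\norm A<1$. Put
\[
 Z:=\delta(T-A)\quad\text{and}\quad S:=A^\top Z+Z^\top A+Z^\top\tM^2Z.
\]
Then $\norm Z\le1/50$, $\norm S\le1/20$, and
\[
 M_+=M-MSM=M^{1/2}(I_n-V)M^{1/2},\quad\text{where}\quad V:=M^{1/2}SM^{1/2}.
\]
Hence $M_+$ is positive definite and $\norm{A_+}<1$. Since
$(I_n-V)^{-1}\preceq I_n+V+2V^2$,
\[
 M_+^{-1}\preceq M^{-1}+S+2SMS\preceq M^{-1}+S+2S^2.
\]
For $T=0$, the matrix $S$ equals
$S_0:=-2\delta A^\top A+\delta^2A^\top AM^2$. This is a function of
$A^\top A$, and
\[
 S_0+2S_0^2\preceq(-2\delta+9\delta^2)A^\top A\preceq-\delta A^\top A.
\]
In general,
$\norm{S-S_0}_*\le2\delta\tau+2\delta^2\tau+\delta^2\tau^2\le3\delta\tau$.
The symmetric matrix $S+2S^2-S_0-2S_0^2$ therefore has nuclear norm at most
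$4\delta\tau$. Let $Y$ be its positive part. We obtain
\begin{equation}\label{eq:loewner}
 M_+^{-1}\preceq M^{-1}-\delta A^\top A+Y,\quad Y\succeq0,\quad
 \tr Y\le4\delta\tau.
\end{equation}

Let $d_{1,w}\ge\dots\ge d_{n,w}\ge0$ be the eigenvalues of $M_w^{-1}-I_n$. The
eigenvalues of $A_w^\top A_w$ are $\alpha_{i,w}:=d_{i,w}/(1+d_{i,w})$. The
function $d\mapsto d-\delta d/(1+d)$ is increasing. Adding $Y$ to a symmetric
matrix raises its ordered eigenvalues by nonnegative amounts with sum
$\tr Y$. Thus \eqref{eq:loewner} gives numbers $\gamma_{i,w}\ge0$ with
\begin{equation}\label{eq:cups}
 d_{i,w+1}\le d_{i,w}-\delta\alpha_{i,w}+\gamma_{i,w}
 \quad\text{and}\quad\sum_i\gamma_{i,w}\le4\delta\tau_w.
\end{equation}
In particular, $\norm{M_W^{-1}}\le1+8\delta NL\le N$. This is the first claim.

Fix $i$ with $\alpha_{i,W}>0$. Let $v<W$ be the last index with
$\alpha_{i,v}\le\alpha_{i,W}/2$. It exists because $\alpha_{i,0}=0$. We have
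$d_{i,W}-d_{i,v}\ge\alpha_{i,W}-\alpha_{i,v}$. Summing \eqref{eq:cups} gives
\[
 \sum_{w=v}^{W-1}\gamma_{i,w}
 \ge d_{i,W}-d_{i,v}+\delta\sum_{w=v+1}^{W-1}\alpha_{i,w}
 \ge\frac{\alpha_{i,W}}2\bigl(1+\delta(W-1-v)\bigr)
 \ge\frac{\alpha_{i,W}}2\,\delta(W-v).
\]
Hence $\alpha_{i,W}\le(2/\delta)\sum_{w<W}\gamma_{i,w}/(W-w)$. Sum over $i$,
and treat the terms with $W-w\le N$ and $W-w>N$ separately:
\[
 \norm{A_W}_F^2\le8\sum_{w<W}\frac{\tau_w}{W-w}
 \le8\bigl(L(1+\ln N)+2L\bigr)\le8L\ell.\qedhere
\]
\end{proof}

We now construct one layer. Fix $\rho>0$ and suppose that each point $x_t$
arrives together with a matrix $A_t\in\R^{m\times n}$. We call these data
\emph{admissible at scale $\rho$} if, for all $s$ and $t$,
\begin{equation}\label{eq:adm}
 \norm{A_t}^2\le1-1/N,\quad\norm{A_t}_F^2\le8L\ell,\quad
 \norm{A_s-A_t}\le N^{-7}\norm{x_s-x_t}/\rho.
\end{equation}
For admissible data, define
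\[
 q_s(x):=Q\norm{M_s(x-x_s)}^2/\rho^2\quad\text{and}\quad
 \cE_s:=\{x:q_s(x)\le Q\}.
\]
We have $\norm{M_s^{-1}}=\norm{\tM_s^{-1}}\le N$, so the ellipsoid $\cE_s$
lies in $\ball[x_s,N\rho]$. Both $\norm{M_s-M_t}$ and $\norm{\tM_s-\tM_t}$ are
at most $2\norm{A_s-A_t}$.

We form $k$ partitions by removing ellipsoids in order of arrival, as Bartal
does with balls~\cite{B1996}. The next lemma chooses their sizes so that every
point avoids the boundaries in at least one partition. A future point is
unknown, but the perceptron algorithm gives a short list of possible forecasts
of its distances. The passage from a mistake bound to such a list comes from
online learning~\cite{BPS2009}.

\begin{lemma}\label{lem:radii}
For admissible data, one can choose integers
$r_{s1},\dots,r_{sk}\in\{1,\dots,2\ell\}$ online at each time $s$ with the
following property. For every $t$, there are $j\le k$ and $a\le t$ such that
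\begin{equation}\label{eq:padded}
 q_a(x_t)\le10r_{aj}\quad\text{and}\quad
 q_s(x_t)\ge10r_{sj}+1\quad\text{for each}\quad s<a.
\end{equation}
\end{lemma}
\begin{proof}
A \emph{forecaster} consists of an index $i\le N$, an integer
$\nu\in\{0,\dots,Q\}$, and a list of at most $9Q^2$ pairs
$(s',\epsilon)\in\{1,\dots,N\}\times\{-1,1\}$. There are at most
$N(Q+1)(2N+1)^{9Q^2}<2^{k-1}$ forecasters. For $s\ge i$, put
\[
 p_s:=\sqrt Q\,M_i(x_s-x_i)/\rho\quad\text{and}\quad
 z_s:=\frac1{9Q}\sum\epsilon\,p_{s'},
\]
where the sum runs over the entries of the list with $i\le s'\le s$. At time
$s$, the forecaster announces $\hat r_s:=\infty$ if $s<i$ or
$\norm{p_s}^2>9Q$. Otherwise, $\hat r_s$ is the integer nearest to
$(\nu+\norm{p_s}^2-2\ip{z_s}{p_s})/10$, with ties rounded down. All
announcements are online.

We claim that for each $t$ some forecaster satisfies, for every $s$,
\begin{equation}\label{eq:forecast}
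 |q_s(x_t)-10\hat r_s|\le9,\quad\text{or}\quad
 \hat r_s=\infty\ \text{ and }\ q_s(x_t)>Q.
\end{equation}
Let $i\le t$ be the first index with $x_t\in\cE_i$. Then
\eqref{eq:forecast} holds for $s<i$, and $\norm{p_t}^2\le Q$. Suppose that
$s\ge i$ and that $q_s(x_t)\le Q$ or $\norm{p_s}^2\le9Q$. The points
$x_i,x_s,x_t$ are then within $4N\rho$ of each other. By \eqref{eq:adm},
$\norm{M_s^2-M_i^2}\le16N^{-6}$, and hence
\begin{equation}\label{eq:frozen}
 \bigl|q_s(x_t)-\norm{p_t-p_s}^2\bigr|\le256\,QN^{-4}\le1.
\end{equation}
In particular, $q_s(x_t)\le Q$ implies $\norm{p_s}\le3\sqrt Q$. This proves
\eqref{eq:forecast} when $\norm{p_s}^2>9Q$.

Set $\nu:=\lfloor\norm{p_t}^2\rfloor$. To construct the list, start with
$z=0$ and take the indices $s\ge i$ with $\norm{p_s}^2\le9Q$ in increasing
order. While $|\ip{p_t-z}{p_s}|>1$, let $\epsilon$ be the sign of this inner
product, append $(s,\epsilon)$, and add $\epsilon p_s/(9Q)$ to $z$. Each entry
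decreases $\norm{p_t-z}^2$ by at least $1/(9Q)$. Thus there are at most $9Q^2$
entries, and $|\ip{p_t-z_s}{p_s}|\le1$ for each index considered. It follows
that $\nu+\norm{p_s}^2-2\ip{z_s}{p_s}$ differs from $\norm{p_t-p_s}^2$ by at
most $3$. Estimate \eqref{eq:frozen} adds $1$ and rounding adds $5$. This
proves the claim.

Give each forecaster $k$ weights. Its $j$th weight is $1$ until the first time
$s$ with $r_{sj}\ge\hat r_s$. From then on, the weight is $2$ if
$r_{sj}=\hat r_s$ and $0$ if $r_{sj}>\hat r_s$. Let $\Phi$ be the sum, over all
forecasters, of the products of their weights. Initially $\Phi<2^{k-1}$.

At time $s$, consider independent random values $r_{sj}$ with
$\Pr(r_{sj}=r)=2^{-r}$ for $r\ge1$. Since $\Pr(r_{sj}=r)=\Pr(r_{sj}>r)$, the
expected new value of $\Phi$ is at most the old one. All $k$ values are at most
$2\ell$ with probability at least $1-k/N^2\ge1-1/(2N)$. Hence some choice in
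$\{1,\dots,2\ell\}^k$ multiplies $\Phi$ by at most $(1-1/(2N))^{-1}$. Take the
lexicographically first such choice. Since $(1-1/(2N))^{-N}\le2$, we have
$\Phi<2^k$ at all times.

Fix $t$ and a forecaster satisfying \eqref{eq:forecast}. Since $q_t(x_t)=0$,
it announces $\hat r_t=0$. After time $t$, all its weights are therefore $0$ or
$2$. They cannot all be $2$. Thus there are $j$ and $a\le t$ with
$r_{aj}>\hat r_a$ and $r_{sj}<\hat r_s$ for $s<a$. Together with
\eqref{eq:forecast} and $Q\ge20\ell+1$, this gives \eqref{eq:padded}.
\end{proof}

\begin{proposition}\label{prop:layer}
To data admissible at scale $\rho$ one can assign a $C^\infty$ map
$g:\R^n\to\R^m$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:online}
The germ of $g$ at $x_t$ depends only on $\rho$ and on $(x_s,A_s)$ for
$s\le t$. If $A_1=0$, then $g$ is constant on $\ball(x_1,\rho/N)$.
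\item\label{it:size}
We have $\norm{g(x)}\le2\delta\rho$ and $\norm{\nabla g(x)}\le1$ for all $x$.
The Jacobian $\nabla g$ is Lipschitz with constant $N^4/\rho$.
\item\label{it:jac}
Let $\Delta_t$ be the largest distance $\norm{x_s-x_t}$ that does not exceed
$N\rho$. Then
\[
 \nabla g(x_t)=\delta\tM_t(T_t-A_t)M_t,\quad\text{where}\quad
 \norm{T_t}_*\le L\min\{1,N\Delta_t/\rho\}.
\]
\item\label{it:sep}
If $v:=x_t-x_s$ satisfies $4\rho\le\norm v\le8\rho$, then
\[
 \norm{A_tv+g(x_t)-g(x_s)}\ge\frac{\delta}{16k}\norm v.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a $C^\infty$ function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,0]$,
$\chi=0$ on $[1,\infty)$, and $|\chi'|\le2$. Put $\theta:=\chi^{\ell+1}$. The
cases $\chi\ge1/2$ and $\chi<1/2$ give $|\theta'|\le8\ell(\theta+1/N)$. With
the integers from Lemma~\ref{lem:radii}, set
\[
 b_{sj}:=\theta(q_s-10r_{sj}),\quad
 P_{sj}:=\prod_{i<s}(1-b_{ij}),\quad\phi_{sj}:=P_{sj}b_{sj}.
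\]
The functions $b_{sj}$ and $\phi_{sj}$ are supported in $\cE_s$, and
$\sum_s\phi_{sj}\le1$. Near $x_t$ we have $b_{tj}=1$. There,
$\sum_s\phi_{sj}=1$ and $\phi_{sj}=0$ for $s>t$. The bound on $\theta'$ gives
\begin{equation}\label{eq:bump}
 \norm{\nabla b_{sj}}\le\norm{M_s^{-1}\nabla b_{sj}}
 \le16\,Q\ell\,(b_{sj}+1/N)/\rho.
\end{equation}
Regard $\phi_{sj}$ as a polynomial in $b_{1j},\dots,b_{Nj}$. Then
\[
 \sum_s\Bigl|\frac{\partial\phi_{sj}}{\partial b_{ij}}\Bigr|
 =P_{ij}\Bigl(1+\sum_{s>i}b_{sj}\prod_{i<i'<s}(1-b_{i'j})\Bigr)\le2P_{ij}.
\]
Hence, for every $H\in\R^{n\times n}$,
\begin{equation}\label{eq:gentle}
 \sum_s\norm{H\nabla\phi_{sj}}\le2\sum_sP_{sj}\norm{H\nabla b_{sj}},
 \quad\text{while}\quad\sum_sP_{sj}(b_{sj}+1/N)\le2.
\end{equation}
Estimates of this type underlie the partitions of unity in~\cite{LN2005}.

At time $s$, choose unit vectors $u_{s1},\dots,u_{sk}\in\R^m$ in turn, so that
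\begin{equation}\label{eq:fresh}
 \norm{A_s^\top u_{sj}}\le\mu\quad\text{and}\quad
 |\ip{u_{sj}}{u'}|\le\mu\quad\text{for each vector $u'$ chosen earlier}.
\end{equation}
Such vectors exist. A uniformly random element of $\{\pm m^{-1/2}\}^m$
violates the first condition with probability at most
$\norm{A_s}_F^2/(m\mu^2)\le1/2$. By Hoeffding's inequality, it violates the
second with probability at most $2Nk\exp(-m\mu^2/2)<1/2$. We take the
lexicographically first suitable element. Define
\[
 \psi_{sj}(x):=\rho u_{sj}-A_sM_s(x-x_s)\quad\text{and}\quad
 g(x):=\frac\delta k\sum_{j=1}^k\sum_{s=1}^N\phi_{sj}(x)\,\tM_s\psi_{sj}(x).
\]
On $\cE_s$ we have $\norm{\psi_{sj}}\le2\rho$.

For part~\ref{it:online}, note that only the terms with $s\le t$ contribute
near $x_t$. On $\ball(x_1,\rho/N)$, we have $\phi_{1j}=1$ for all $j$. If
$A_1=0$, the maps $\psi_{1j}$ are constant.

For part~\ref{it:size}, the bound on $g$ is immediate. By \eqref{eq:bump} and
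\eqref{eq:gentle}, $\sum_s\norm{\nabla\phi_{sj}}\le64\,Q\ell/\rho$. Thus
$\norm{\nabla g}\le\delta(1+128\,Q\ell)\le1$. The first and second derivatives
of $b_{sj}$ are $O(\ell^2/\rho)$ and $O(\ell^4/\rho^2)$. Each $\phi_{sj}$ has at
most $N$ factors, so its second derivative is $O(N^2\ell^4/\rho^2)$. The second
derivative of $g$ is therefore $O(N^3\ell^4/\rho)$, which is at most
$N^4/\rho$.

For part~\ref{it:jac}, put $B_s:=\tM_sA_sM_s$. The product rule gives the
stated formula with $T_t=T'+T''$, where
\[
\begin{aligned}
 T'&:=\frac1k\sum_{j,s}\bigl(\tM_t^{-1}\tM_s\psi_{sj}(x_t)\bigr)
        \bigl(M_t^{-1}\nabla\phi_{sj}(x_t)\bigr)^\top,\\
 T''&:=\frac1k\sum_{j,s}\phi_{sj}(x_t)\,\tM_t^{-1}(B_t-B_s)M_t^{-1}.
\end{aligned}
\]
Only indices with $x_t\in\cE_s$ contribute. For these,
$\norm{x_s-x_t}\le\Delta_t\le N\rho$. By \eqref{eq:adm}, both
$\norm{M_t^{-1}M_s}$ and $\norm{\tM_t^{-1}\tM_s}$ are at most $2$. Use
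\eqref{eq:bump} and \eqref{eq:gentle} with $H=M_t^{-1}$ to get
\[
 \norm{T'}_*\le4\rho\cdot128\,Q\ell/\rho=512\,Q\ell.
\]
If $\Delta_t\le\rho/N$, then $q_s(x_t)<1$ whenever $x_t\in\cE_s$. In this case,
all gradients $\nabla b_{sj}(x_t)$ vanish and $T'=0$. Finally,
$\norm{B_t-B_s}\le5\norm{A_t-A_s}$, and $T''$ has rank at most $m\le N$. Hence
$\norm{T''}_*\le5N^{-4}\Delta_t/\rho\le1$. These estimates prove
part~\ref{it:jac}.

For part~\ref{it:sep}, Lemma~\ref{lem:radii} gives $a$ and $j$ with
$\phi_{aj}(x_t)=1$. If $\cE_i$ contains $x_s$ or $x_t$, then
$\norm{x_i-x_a}\le(2N+8)\rho$, and so $\norm{A_i-A_a}\le\mu$. This applies in
particular to $i=t$.

Suppose first that $\phi_{aj}(x_s)>0$. Both points lie in $\cE_a$, so
$\norm{M_av}\le2\rho\le\norm v/2$. Therefore
$\norm{A_av}\ge\norm{A_a^\top A_av}\ge\norm v/2$. By part~\ref{it:size},
\[
 \norm{A_tv+g(x_t)-g(x_s)}\ge(1/2-\mu)\norm v-4\delta\rho\ge\norm v/4.
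\]
Now suppose that $\phi_{aj}(x_s)=0$, and put $u:=u_{aj}$. Let
$x\in\{x_s,x_t\}$ and $x\in\cE_i$. Then $\norm{A_i^\top u}\le2\mu$, and
\[
 \ip u{\tM_i\psi_{ij'}(x)}
 =\rho\ip u{u_{ij'}}-\ip{A_i^\top u}{\rho A_i^\top u_{ij'}+M_i^2(x-x_i)}.
\]
By \eqref{eq:fresh}, this number is within $5\mu\rho$ of $\rho$ if
$(i,j')=(a,j)$, and within $5\mu\rho$ of zero otherwise. Hence $\ip u{g(x)}$
differs from $\delta\rho\,\phi_{aj}(x)/k$ by at most $5\mu\rho$. Also
$|\ip u{A_tv}|\le16\mu\rho$. We conclude that
\[
 \ip u{A_tv+g(x_t)-g(x_s)}\ge\frac{\delta\rho}k-26\mu\rho
 \ge\frac{\delta\rho}{2k}\ge\frac\delta{16k}\norm v.\qedhere
\]
\end{proof}

It remains to add the layers. As in Assouad's theorem~\cite{A1983}, we split
the dyadic scales into widely spaced sequences and give each sequence its own
coordinates.

\begin{theorem}\label{thm:embed}
There is an absolute constant $C$ with the following property. Let $n\ge1$,
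$\ell\ge C$, and $N=2^\ell$. There are a dimension $m'\le C\ell^{14}$ and a
deterministic rule that assigns to every sequence $x_1,\dots,x_N\in\R^n$ points
$h_1,\dots,h_N\in\R^{m'}$. The point $h_t$ depends only on $x_1,\dots,x_t$, we
have $h_1=0$, and
\begin{equation}\label{eq:embed}
 \frac{\norm{x_s-x_t}}{C\ell^6}\le\norm{h_s-h_t}\le\norm{x_s-x_t}
 \quad\text{for all}\quad s,t.
\end{equation}
\end{theorem}
\begin{proof}
Fix $i\in\{0,\dots,12\ell-1\}$ and set $\rho_w:=2^{-i}N^{-12w}$ for
$w\in\mathbb Z$. Choose $w_0$ so that all points lie in
$\ball(x_1,\rho_{w_0}/N)$. For $w\ge w_0$, define recursively
\[
 G_w:=\sum_{w_0\le w'<w}g_{w'}\quad\text{and}\quad A_t^w:=\nabla G_w(x_t),
\]
where $g_w$ is the map that Proposition~\ref{prop:layer} assigns to the data
$(x_t,A_t^w)$ at scale $\rho_w$.

We check by induction that these data are admissible. This is clear for
$w=w_0$, where all matrices vanish. Suppose it holds at the scales before $w$.
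By Proposition~\ref{prop:layer}\ref{it:size}, $\nabla G_w$ is Lipschitz with
constant
\begin{equation}\label{eq:hessian}
 2N^4/\rho_{w-1}\le N^{-7}/\rho_w.
\end{equation}
This gives the third condition in \eqref{eq:adm}. Fix $t$. By
part~\ref{it:jac}, the matrices $A_t^{w_0},\dots,A_t^w$ follow the recursion of
Lemma~\ref{lem:recursion}. The nuclear norms satisfy $\tau_{w'}\le L$ and
\[
 \tau_{w'}\le L\sum_{s:\ 0<\norm{x_s-x_t}\le N\rho_{w'}}
 \min\{1,N\norm{x_s-x_t}/\rho_{w'}\}.
\]
For fixed $s$, the finest scale at which $s$ occurs contributes at most one to
this sum. The coarser scales together contribute at most
$N^2\sum_{p\ge1}N^{-12p}\le1$. Thus $\sum_{w'}\tau_{w'}\le2NL$.
Lemma~\ref{lem:recursion} gives the first two conditions in \eqref{eq:adm}.

Set
\[
 G(x):=\sum_{w\ge w_0}\bigl(g_w(x)-g_w(x_1)\bigr).
\]
The series converges by part~\ref{it:size}. We show that $G(x_t)$ is online,
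although $w_0$ depends on all points. By part~\ref{it:online} and induction,
$A_1^w=0$ and $g_w$ is constant on $\ball(x_1,\rho_w/N)$ for all $w$. As long
as this ball contains $x_1,\dots,x_t$, the layer $g_w$ adds nothing to $G$ or
to the Jacobians at these points. We may therefore start at the first scale
where the ball fails to contain them. If there is no such scale, then
$G(x_t)=0$. From that scale on, part~\ref{it:online} shows by induction that
the germs of $g_w$ at $x_1,\dots,x_t$ depend only on these points.

Let $v:=x_t-x_s\ne0$, and take any $w\ge w_0$ with
$\rho_{w+1}\le\norm v\le8\rho_w$. Apply Taylor's estimate with
\eqref{eq:hessian} to $G_w$, and the bound $\norm{g_{w'}}\le2\delta\rho_{w'}$
to the layers with $w'>w$. This gives
\[
 G(x_t)-G(x_s)=A_t^wv+g_w(x_t)-g_w(x_s)+\xi,\quad
 \norm\xi\le8N^{-7}\norm v+\rho_{w+1}.
\]
Hence $\norm{G(x_t)-G(x_s)}\le4\norm v$. If $4\rho_w\le\norm v\le8\rho_w$,
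then $\norm\xi\le9N^{-7}\norm v$, and part~\ref{it:sep} gives
\begin{equation}\label{eq:lowerG}
 \norm{G(x_t)-G(x_s)}\ge\frac\delta{32k}\norm v.
\end{equation}

Write $G^{(i)}$ for this map and put
\[
 h_t:=\frac1{4\sqrt{12\ell}}\bigl(G^{(0)}(x_t),\dots,G^{(12\ell-1)}(x_t)\bigr)
 \in\R^{12\ell m}.
\]
The upper bound in \eqref{eq:embed} follows. Every integer power of two occurs
as $\rho_w$ for some $i$ and $w$. Thus every pair satisfies
\eqref{eq:lowerG} for some $i$. Finally, \eqref{eq:param} gives
$12\ell m=O(\ell^{14})$ and $\sqrt\ell\,k/\delta=O(\ell^6)$.
\end{proof}

\begin{remark}
Every metric space with $N$ points has a deterministic online embedding into
Hilbert space with distortion $O(\sqrt N\log N)$~\cite[Theorem~1]{BFT}. Write
the images in Gram--Schmidt coordinates and apply Theorem~\ref{thm:embed}. The
result has dimension $O(\log^{14}N)$ and distortion $O(\sqrt N\log^7N)$.
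Distortion of order $\sqrt N$ is necessary in every dimension~\cite{NR}. Thus a
polylogarithmic dimension costs only a polylogarithmic factor.
\end{remark}

\section{A Lower Bound for Deterministic Methods}\label{sec:lower}
We first extend finite data to a regular map. The last two shears below go
back to Klee~\cite{Klee1955}. The first shear is a Johnson--Lindenstrauss step
that makes room for them inside $\R^n$.

\begin{lemma}\label{lem:shears}
Let $\ell\ge1$, $N=2^\ell$, $d:=12\ell<n$, and $\Lambda\ge1$. Suppose that
$x_0,\dots,x_N\in\R^n$ and $y_0,\dots,y_N\in\R^{n-d}$ satisfy
\begin{equation}\label{eq:data}
 \norm{x_s-x_t}/\Lambda\le\norm{y_s-y_t}\le2\norm{x_s-x_t}
 \quad\text{for all}\quad s,t.
\end{equation}
Then there is $f\in\cF_0(n,3010\Lambda)$ such that, for each $t$,
\[
 f(x)=(0,y_t)+x-x_t\quad\text{for all $x$ near $x_t$}.
\]
\end{lemma}
\begin{proof}
Write $x_t=(a_t,b_t)\in\R^d\times\R^{n-d}$. We claim that some
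$\Gamma\in\R^{d\times(n-d)}$ satisfies
\begin{equation}\label{eq:gauss}
 \norm{\Gamma b}\le2\norm b\quad\text{and}\quad\norm{a+\Gamma b}\ge\norm b/2
\end{equation}
for every difference $(a,b)=x_s-x_t$. Take independent normal entries with mean
zero and variance $1/d$. For $b\ne0$, the variable
$d\norm{\Gamma b}^2/\norm b^2$ is chi-square with $d$ degrees of freedom. By
the Chernoff bounds, each of the events $\norm{\Gamma b}>2\norm b$ and
$\norm{\Gamma b}<\norm b/2$ has probability at most $e^{-d/4}$. Moving a ball
away from the origin does not increase its Gaussian measure~\cite{An1955}.
Hence the event $\norm{a+\Gamma b}<\norm b/2$ obeys the same bound. The claim
follows from $2N^2e^{-d/4}<1$.

Put $p_t:=a_t+\Gamma b_t$. For $(a,b)=x_s-x_t$, \eqref{eq:gauss} gives
$\norm b\le2\norm{p_s-p_t}$ and $\norm a\le5\norm{p_s-p_t}$. Therefore
\[
 \norm{x_s-x_t}/6\le\norm{p_s-p_t}\le3\norm{x_s-x_t}.
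\]
It follows that the assignments
\[
 \psi_1(b_t):=\Gamma b_t,\quad\psi_2(p_t):=y_t-b_t,\quad\psi_3(y_t):=-p_t
\]
are well defined and Lipschitz with constants $2$, $14$, and $3\Lambda$. Take
their piecewise affine extensions from Lemma~\ref{lem:extend} and set
\[
\begin{gathered}
 S_1(a,b):=(a+\psi_1(b),b),\quad S_2(a,b):=(a,b+\psi_2(a)),\\
 S_3(a,b):=(a+\psi_3(b),b).
\end{gathered}
\]
These shears are piecewise affine bijections with determinant one. They and
their inverses are Lipschitz with constants $7$, $43$, and $10\Lambda$. They
act on the data by
\[
 (a_t,b_t)\mapsto(p_t,b_t)\mapsto(p_t,y_t)\mapsto(0,y_t),
\]
and each is a translation near the point at which it is applied. Take
$f:=S_3\circ S_2\circ S_1$.
\end{proof}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $n\ge1$,
$\kappa\ge1$, and let $N$ be a positive integer with
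\begin{equation}\label{eq:budget}
 N\le\exp\bigl(c\min\{n^{1/14},\kappa^{1/6}\}\bigr).
\end{equation}
For every deterministic method, there is $f\in\cF_0(n,\kappa)$ with zero $\bx$
such that $\norm{f(x_1)}=\norm{x_1-\bx}=1$ and
\begin{equation}\label{eq:stall}
 \norm{f(x_t)}\ge1,\quad\norm{x_t-\bx}\ge0.99,\quad\nabla f(x_t)=I_n
 \quad\text{for each}\quad t\le N.
\end{equation}
\end{theorem}
\begin{proof}
For $N=1$, take $f(x):=x-x_1+u$ with a unit vector $u$. Let $N\ge2$, and let
$\ell$ be the least integer that is at least $\log_2N$ and at least the
constant $C$ of Theorem~\ref{thm:embed}. Then $\ell=O(\log N)$. For small $c$,
condition \eqref{eq:budget} implies
\[
 n\ge C\ell^{14}+400\ell\quad\text{and}\quad\kappa\ge6020\,C\ell^6.
\]
We use only these two inequalities, so we may replace $N$ by $2^\ell$. Put
$d:=12\ell$.

Run the method and pass its points to the rule of Theorem~\ref{thm:embed}. At
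$x_t$, answer with the germ of
\begin{equation}\label{eq:answer}
 x\mapsto(0,y_t)+x-x_t,\quad\text{where}\quad
 y_t:=(h_t,1,0,\dots,0)\in\R^{n-d}.
\end{equation}
This is possible because $h_t$ depends only on $x_1,\dots,x_t$. A repeated
point receives the same answer by \eqref{eq:embed}.

After $N$ answers, put $v_t:=x_t-x_1$. Choose a unit vector $u$ with
$|\ip u{v_t}|\le\norm{v_t}/10$ for all $t$. A random element of
$\{\pm n^{-1/2}\}^n$ fails this test with probability at most
$2Ne^{-n/200}<1$. Set $x_0:=x_1+u$ and $y_0:=0$. For $t\ge1$,
\[
 \bigl|\norm{x_t-x_0}^2-1-\norm{v_t}^2\bigr|\le\norm{v_t}/5.
\]
Thus $\norm{x_t-x_0}^2\ge0.99$, and this square lies between $0.9$ and $1.1$
times $1+\norm{v_t}^2$. Since $h_1=0$, \eqref{eq:embed} gives
\[
 \frac{1+\norm{v_t}^2}{(C\ell^6)^2}\le\norm{y_t-y_0}^2=1+\norm{h_t}^2
 \le1+\norm{v_t}^2.
\]
Hence \eqref{eq:data} holds for $0\le s,t\le N$ with $\Lambda:=2C\ell^6$.

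Lemma~\ref{lem:shears} gives $f\in\cF_0(n,\kappa)$ with $f(x_0)=0$ and with the
germs \eqref{eq:answer}. By induction on $t$, the method generates the same
points $x_1,\dots,x_N$ when it is applied to $f$. Now $\bx=x_0$ and
$\norm{f(x_t)}^2=1+\norm{h_t}^2$. All claims follow.
\end{proof}

\begin{corollary}\label{cor:nopoly}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A deterministic method that halves the residual, or the distance to the
solution, for every $f\in\cF_0(n,\sqrt n)$ needs more than $\exp(cn^{1/14})$
points in the worst case. In particular, no bound polynomial in $n$ and
$\kappa$ is possible.
\item Suppose a method starts at a fixed point $x_1$ and uses at most $B$
random bits and $N$ points. If $2^BN$ does not exceed the right-hand side of
\eqref{eq:budget}, then some $f\in\cF_0(n,\kappa)$ satisfies
\eqref{eq:stall} for all values of the bits.
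\end{enumerate}
\end{corollary}
\begin{proof}
For (i), note that $(\sqrt n)^{1/6}\ge n^{1/14}$. For (ii), apply
Theorem~\ref{thm:lower} to the deterministic method that runs through all $2^B$
values of the bits.
\end{proof}

\begin{remark}
Apply the semismooth$^*$ Newton method to $F:=f/\kappa$ with $f$ from
Theorem~\ref{thm:lower}. Since $F$ is nonexpansive,
$\norm{F(x)}\le\sqrt2\,\dist((x,0),\gph F)$. Thus $(x,F(x))$ is a valid
approximation step with factor $\sqrt2$. At each of the first $N$ points, every
regular coderivative pair gives the same Newton correction $-f(x_t)$. The lower
bound therefore does not come from a poor approximation step, a poor choice of
pair, or an ill-conditioned linear system.
\end{remark}

\begin{remark}
We may use the $C^\infty$ extensions of Lemma~\ref{lem:extend} in
Lemma~\ref{lem:shears}. Theorem~\ref{thm:lower} then holds for
volume-preserving $C^\infty$ diffeomorphisms in $\cF(n,\kappa)$. Hence
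smoothness without a quantitative bound does not help either.
\end{remark}

\section{Upper Bounds}\label{sec:upper}
The constants $n$ and $\kappa$ do give a finite deterministic bound.

\begin{proposition}\label{prop:net}
A deterministic method halves the residual of every $f\in\cF(n,\kappa)$ with at
most $(1+4\kappa^2)^n$ evaluations after the first.
\end{proposition}
\begin{proof}
Let $r:=\norm{f(x_1)}>0$. The ball $\ball[x_1,\kappa r]$ contains $\bx$. By
comparison of volumes, it has an $r/(2\kappa)$-net with at most
$(1+4\kappa^2)^n$ points. The point of the net nearest to $\bx$ has residual at
most $r/2$.
\end{proof}

For volume-preserving maps, a random walk needs only polynomially many
evaluations. The argument is a standard conductance estimate. The idea of
transporting isoperimetry by a volume-preserving bi-Lipschitz map appears in
the work of Abbasi-Yadkori et al.~\cite{ABGM} on sampling from nonconvex sets.

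\begin{algorithm}[H]
\caption{Random walk on the residual}\label{alg:walk}
Let $r:=\norm{f(x_1)}>0$, $\lambda:=8n/r$, and $\eta:=1/(\lambda\kappa)$. Draw
$z_0$ uniformly from $\ball[x_1,\eta]$. For $i=0,1,\dots$, do the following.
\begin{enumerate}[leftmargin=1.7em]
\item Draw $z$ uniformly from $\ball[z_i,\eta]$.
\item With probability
$\frac12\min\{1,\exp(\lambda\norm{f(z_i)}-\lambda\norm{f(z)})\}$, set
$z_{i+1}:=z$. Otherwise, set $z_{i+1}:=z_i$.
\end{enumerate}
\end{algorithm}

We use two known results. First, let $\nu$ be a probability measure on $\R^n$
with a log-concave density and mean zero. For every measurable partition
$S_1,S_2,S_3$ of $\R^n$,
\begin{equation}\label{eq:iso}
 \nu(S_3)\ge c_0\,\frac{\dist(S_1,S_2)}{\int\norm y\,d\nu(y)}\,\nu(S_1)\nu(S_2),
\end{equation}
where $c_0>0$ is absolute~\cite{KLS1995,LV2007}. Second, consider a reversible
Markov chain with kernel $P$ and stationary law $\pi$ that stays in place with
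probability at least $1/2$. Its conductance $\Phi$ is the infimum of
$\pi(S)^{-1}\int_SP(x,S^c)\,d\pi(x)$ over the sets with $0<\pi(S)\le1/2$. If
the initial law is at most $R\pi$, then the total variation distance to $\pi$
after $i$ steps is at most $\sqrt R\,(1-\Phi^2/2)^i$~\cite{LS1993}.

\begin{theorem}\label{thm:walk}
Let $f\in\cF(n,\kappa)$ preserve Lebesgue measure. If
$i\ge Cn^5\kappa^4\log(2n\kappa)$, then Algorithm~\ref{alg:walk} gives
$\norm{f(z_i)}\le r/2$ with probability at least $1/2$.
\end{theorem}
\begin{proof}
The walk is reversible with respect to the law $\pi$ with density proportional
to $e^{-\lambda\norm{f(x)}}$. The image $\nu$ of $\pi$ under $f$ has density
proportional to $e^{-\lambda\norm y}$. Thus $\int\norm y\,d\nu=n/\lambda=r/8$.
By Markov's inequality, the set where $\norm f>r/2$ has $\pi$-measure at most
$1/4$.

The function $\lambda\norm f$ changes by at most one over a step. Hence every
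proposal is accepted with probability at least $1/(2e)$. If
$\norm{x-x'}\le\eta/n$, the balls $\ball[x,\eta]$ and $\ball[x',\eta]$ share a
ball of radius $\eta(1-1/(2n))$, which has at least half their volume. For
every measurable $S$, it follows that
\begin{equation}\label{eq:overlap}
 P(x,S^c)+P(x',S)\ge1/(4e)>1/12.
\end{equation}

Let $0<\pi(S)\le1/2$. Put
\[
 S_1:=\{x\in S:P(x,S^c)<1/24\},\quad S_2:=\{x\notin S:P(x,S)<1/24\},
\]
and let $S_3$ be the rest of $\R^n$. By reversibility,
$\int_SP(x,S^c)\,d\pi\ge\pi(S_3)/48$. If $\pi(S_1)<\pi(S)/2$ or
$\pi(S_2)<\pi(S^c)/2$, then $\pi(S_3)\ge\pi(S)/2$. Otherwise, note that
$\dist(f(S_1),f(S_2))\ge\eta/(n\kappa)$ by \eqref{eq:overlap}. Then
\eqref{eq:iso} gives $\pi(S_3)\ge c_0\pi(S)/(8n^2\kappa^2)$. Hence
$1/\Phi=O(n^2\kappa^2)$.

Let $\omega_n$ be the volume of the unit ball. The normalizing constant of
$\pi$ is $n!\,\omega_n\lambda^{-n}$, and $\lambda\norm f\le8n+1$ on
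$\ball[x_1,\eta]$. Thus the law of $z_0$ is at most $R\pi$ with
$R:=e^{8n+1}n!\,\kappa^n$. After the stated number of steps, the total
variation distance to $\pi$ is at most $1/4$.
\end{proof}

Restart the walk from the best point found after each such run. For
$0<\varepsilon\le r/2$, the expected number of evaluations needed to reach
residual $\varepsilon$ is then $O(n^5\kappa^4\log(2n\kappa)\log(r/\varepsilon))$.
On $\cF_0(n,\sqrt n)$, the walk halves the residual with $O(n^7\log(2n))$
expected evaluations. By Corollary~\ref{cor:nopoly}, every deterministic method
needs more than $\exp(cn^{1/14})$ on the same class.

\section{Conclusions}
Strong metric regularity, Lipschitz continuity, and semismoothness$^*$ give a
unique solution, an error bound, and local superlinear convergence. Even when
they hold on the whole space with polynomial constants, they do not give an
efficient deterministic method. A polynomial bound for such a method must use a
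further assumption, such as a quantitative bound on the linearization error or
monotonicity, or it must use nonlocal information. For volume-preserving maps,
randomization removes the need for these assumptions.

We have not optimized the exponents $1/14$ and $1/6$. Two questions remain
open. Our lower bound needs $\kappa$ to grow polylogarithmically with the number
of evaluations, so it does not settle the case of a fixed $\kappa$. We also do
not know whether a randomized method can be polynomial on all of
$\cF(n,\kappa)$, where the Jacobian determinant may vary by an exponential
factor.

\end{document}
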